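\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[breaklinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Period relations and non-vanishing modulo $\ell$]{Period relations and non-vanishing modulo $\ell$ of twisted modular $L$-values}
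\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11F67; Secondary 11F33, 11G40}
\keywords{Period relations, modular symbols, Dirichlet twists, non-vanishing modulo $\ell$}

\begin{abstract}
Let $f$ be a newform of weight $2$ and level $N$ whose Galois representation modulo a prime above $\ell$ is absolutely irreducible. For every multiple $M$ of $N$ with $\ell\nmid M\varphi(M)$, we prove that at least $cM^{1/4}/\log M$ Dirichlet characters modulo $M$ give a twisted central $L$-value that does not vanish modulo that prime. The constant $c>0$ is absolute, and there is a version for all multiples of $N$ prime to $\ell$. This is a $\GL_2$ counterpart, with a smaller exponent, of a theorem of Burungale and Sun. The earlier bound of Lee and Sun amounts to a constant number of characters per modulus, on average over the moduli. The main step is a general fact about the three-term period relation over $\Z/M\Z$: if the diagonal translates of a solution span a small space, then so do its periods around closed paths.
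\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Motivation}

Let $f(z)=\sum_{n\geq1}a_ne^{2\pi inz}$ be a normalized newform of weight $2$, level $N$ and character $\psi$, and put
\begin{align}\label{Lambda}
\Lambda(r):=2\pi i\int_{i\infty}^{r}f(z)\,dz,\qquad r\in\mathbb{P}^1(\Q).
\end{align}
Fix a prime $\ell$ and an extension $\ord$ of the $\ell$-adic valuation to $\overline{\Q}\subset\mathbb{C}$, with valuation ring $\cO$ and maximal ideal $\lambda$. By the work of Manin \cite{manin}, Drinfeld \cite{drinfeld} and Shimura \cite{shimura}, there are periods $\Omega^\pm\in\mathbb{C}^\times$ such that each of the functions
\begin{align}\label{xi}
\xi^\pm(r):=\frac{\Lambda(r)\pm\Lambda(-r)}{2\Omega^\pm}
\end{align}
takes values in $\cO$ and is not identically zero modulo $\lambda$. For a Dirichlet character $\chi$, let $f_\chi$ be the newform attached to the twist of $f$ by $\chi$, and set
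\begin{align}\label{Lalg}
\cL(\chi):=\frac{L(f_\chi,1)}{\Omega^\pm}\in\overline{\Q},\qquad \chi(-1)=\pm1.
\end{align}
All our moduli are prime to $\ell$, so the customary Gauss sum is a unit of $\cO$ and has been left out. We write $\bar\rho$ for the semisimple Galois representation of $f$ over $\cO/\lambda=\overline{\mathbb{F}}_\ell$. When $\bar\rho$ is irreducible, $\cL(\chi)$ is expected to be non-zero modulo $\lambda$ for a typical $\chi$. Our subject is the number of characters of a given modulus for which this can be proved.

For Dirichlet $L$-values, Washington \cite{washington} treated the powers of a fixed prime. Burungale and Sun \cite{bs} obtained a bound for general moduli. In the formulation of \cite[\S1.3.2]{ls}, if $\ell$ is odd and $\theta$ is a fixed character of modulus prime to $\ell$, then
\begin{align}\label{BS}
\#\{\chi\bmod M:\ \ord L(0,\theta\chi)\leq\ord\varphi(M)\}\gg M^{1/2-\epsilon}
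\end{align}
for large $M$ prime to $\ell$ and to the modulus of $\theta$. When $\ell\nmid\varphi(M)$, the condition in braces says that the $L$-value is not divisible by $\lambda$.

Much less is known for cusp forms. Ash and Stevens \cite{as} proved that twists not divisible by $\lambda$ exist. For special moduli, one good character produces many others by Galois conjugation or by congruences; see Kim and Sun \cite{ks} for powers of a fixed prime, and Kriz and Nordentoft \cite{kn} for characters of $\ell$-power order. For general moduli, the closest result is due to Lee and Sun \cite[\S1.3.2]{ls}. They assume that $\psi=1$, $\ell\nmid 2N$ and $\bar\rho$ is irreducible, and they work with character sums of modular symbols, which give the $L$-values up to Euler-type factors. From an averaged form of a conjecture of Mazur and Rubin, they deduce that $\gg X$ characters satisfy the analogue of the condition in \eqref{BS} when \emph{all} moduli up to $X$ are taken together. As they point out, this is weaker than \eqref{BS}. It leaves the following problem open: \emph{is there a lower bound by a positive power of $M$ for each individual modulus $M$}?

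We solve this problem for the moduli divisible by the level. If $\bar\rho$ is irreducible, $N\mid M$ and $\ell\nmid M$, then
\begin{align}\label{main}
\#\{\chi\bmod M:\ \ord\cL(\chi)\leq\ord\varphi(M)\}\geq c\,\frac{M^{1/4}}{\log M}
\end{align}
with an absolute constant $c>0$; see Theorem \ref{nonvanishing}. We do not reach the exponent $1/2$ of \eqref{BS}, and we make no claim about moduli that are not multiples of $N$.

The proof uses no equidistribution of modular symbols. In Section \ref{rel} we state a theorem on an arbitrary solution of the period relations over $\Z/M\Z$. If its diagonal translates span a space of dimension $s$, then its periods around closed paths span a space of dimension at most $s^4M^{o(1)}$. In Section \ref{newform} we attach a solution to $f$. For this solution $s$ is at most the left side of \eqref{main}, whereas the closed periods span at least $\varphi(M)$ dimensions. Section \ref{applications} contains \eqref{main} and two consequences. All proofs are collected in Section \ref{proofs}.

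\section{Period relations}\label{rel}

Let $M\geq3$, let $G=\GL_2(\Z/M\Z)$, and put
\[
S=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
T'=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
Let $k$ be any field, and let $V$ be a $k[G]$-module on which the scalar matrices act through a character. We say that $F\in V$ satisfies the \emph{period relations} if
\begin{align}\label{period relations}
F+SF=0,\qquad F=TF+T'F.
\end{align}
These are Manin's relations \cite{manin}. The second is the finite form of the three-term equation of Lewis and Zagier \cite{lz}.

For a basis $(u,v)$ of $(\Z/M\Z)^2$, write $[u,v]:=gF$, where $g$ has columns $u$ and $v$. Then \eqref{period relations} gives
\begin{align}\label{symbols}
[u,v]=-[v,-u]=[-u,-v],\qquad [u,v]=[u,u+v]+[u+v,v].
\end{align}

\begin{definition}
A \emph{closed path} is a sequence $u_0,u_1,\dots,u_n=\pm u_0$ in $(\Z/M\Z)^2$ such that all the determinants $\det(u_i,u_{i-1})$ are equal to the same unit. Its \emph{period} is $\sum_{i=1}^n[u_i,u_{i-1}]$. We denote by $V^0(F)$ the span of all these periods, and by $s(F)$ the dimension of the span of the vectors $gF$ with $g\in G$ diagonal.
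\end{definition}

Since $G$ permutes the closed paths, $V^0(F)$ is a submodule of $V$. Put
\begin{align}\label{eta}
\eta:=\frac{|\mathbb{P}^1(\Z/M\Z)|}{\varphi(M)}=\prod_{p\mid M}\frac{p+1}{p-1}\ll(\log\log 3M)^2 .
\end{align}

\begin{theorem}\label{closed periods}
{\bf (Dimension of the closed periods)} If $F\in V$ satisfies \eqref{period relations}, then
\[
\dim V^0(F)\ll s(F)^4\,(\eta\log M)^3,
\]
with an absolute implied constant.
\end{theorem}

\begin{remark}
The proof constructs a subspace $Y\subset V$ of the stated dimension, modulo which every symbol has a ``partial fraction decomposition''
\[
[u,v]\equiv\alpha(u,d)-\alpha(v,d),\qquad d=\det(u,v).
\]
The periods of closed paths then telescope into $Y$. Only linear algebra and random sampling are used, which is why the characteristic of $k$ plays no role.
\end{remark}

\section{The period function of a newform}\label{newform}

From now on, $M$ is a multiple of $N$ that is prime to $\ell$, and a sign $\pm$ is fixed. Given a primitive row vector $(x,y)\in(\Z/M\Z)^2$, choose $g\in\SL_2(\Z)$ whose top row reduces to $(x,y)$, and define
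\begin{align}\label{F}
F(x,y):=\xi^\pm\Big(\frac{g\infty}{M}\Big)-\xi^\pm\Big(\frac{g0}{M}\Big)\in\cO .
\end{align}
We let $G$ act on functions of a primitive row vector $w$ by $(g\Phi)(w)=\Phi(wg)$.

\begin{proposition}\label{twists}
The function $F$ is well defined and has the following properties.
\begin{enumerate}
\item It satisfies \eqref{period relations}, and $F(tx,ty)=\bar\psi(t)F(x,y)$ for every unit $t$.
\item For a character $\chi$ modulo $M$, the function
\[
F_\chi(x,y):=\sum_{t\in(\Z/M\Z)^\times}\bar\chi(t)F(x,ty)
\]
takes values in $\cL(\chi)\cO$ if $\chi(-1)=\pm1$, and is zero otherwise.
\end{enumerate}
\end{proposition}

Merel \cite{merel} gave an explicit formula for the Manin symbols of a newform in terms of twisted $L$-values. Part (2) is a divisibility statement of the same kind, and we prove it directly.

Let $\overline F$ be the reduction of $F$ modulo $\lambda$. It lies in the module $V$ of all $\overline{\mathbb{F}}_\ell$-valued functions with the homogeneity in part (1), so Section \ref{rel} applies to it.

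\begin{proposition}\label{large}
If $\bar\rho$ is irreducible, then $\dim V^0(\overline F)\geq\varphi(M)$.
\end{proposition}

The input here is a form of Ihara's lemma \cite{ihara,ribet1}, obtained in the usual way from the congruence subgroup property.

\section{Arithmetic Applications}\label{applications}

\subsection{Non-vanishing for an individual modulus}

Comparing Theorem \ref{closed periods} with Proposition \ref{large} gives our main result.

\begin{theorem}\label{nonvanishing}
{\bf (Non-vanishing modulo $\lambda$)} There is an absolute constant $c>0$ with the following property. Let $f$ be a newform of weight $2$ and level $N$ such that $\bar\rho$ is irreducible. Let $M$ be a multiple of $N$ with $\ell\nmid M$. Then, for each choice of sign,
\[
\#\{\chi\bmod M:\ \chi(-1)=\pm1,\ \ \ord\cL(\chi)\leq\ord\varphi(M)\}\geq c\,\frac{M^{1/4}}{\log M}.
\]
In particular, if $\ell\nmid\varphi(M)$, then $\cL(\chi)\notin\lambda$ for at least $cM^{1/4}/\log M$ characters modulo $M$ of each parity.
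\end{theorem}

\subsection{Elliptic curves}

Because $c$ does not depend on $f$, we can force the twists to ramify at any prescribed prime beyond an explicit power of the conductor.

\begin{corollary}\label{elliptic}
There is an absolute constant $C$ with the following property. Let $f$ be attached to a semistable elliptic curve $E/\Q$ of conductor $N$. Suppose that $\ell\nmid 2N\varphi(N)$ and that $E[\ell]$ is irreducible. Let $p\geq CN^3(\log N)^4$ be a prime with $p\not\equiv0,1\pmod\ell$. Then $\cL(\chi)$ is a unit of $\cO$ for at least
\[
\frac{c}{2}\,\frac{(Np)^{1/4}}{\log (Np)}
\]
primitive characters $\chi$ of each parity whose conductor divides $Np$ and is divisible by $p$.
\end{corollary}

\subsection{Characters modulo the level}

Merel's formula implies that a newform has a non-vanishing twist by some character modulo its own level. Taking $M=N$ makes this quantitative.

\begin{corollary}\label{level}
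For every newform $f$ of weight $2$ and level $N$, at least $cN^{1/4}/\log N$ characters $\chi$ modulo $N$ of each parity satisfy $L(f_\chi,1)\neq0$.
\end{corollary}

\section{Proofs}\label{proofs}

We begin with a sampling lemma. It counts the elements of a random sample whose removal changes a span. This device is familiar from Clarkson's work on linear programming \cite{clarkson}; see also \cite{gw}.

Consider a finite graph and a finite-dimensional vector space $K$. Suppose that a subspace $K_x\subset K$ is given for each vertex $x$, and a subspace $K_{xy}\subset K$ for each edge $xy$. For a set $A$ of vertices, let $K(A)$ be the sum of the subspaces attached to the vertices and edges contained in $A$.

\begin{lemma}\label{sampling}
Let $0<\theta\leq1/3$. Suppose that there is a random set $I$ of vertices which always satisfies $K(I)=K$, and for which
\[
\Pr(x\in I)\leq\theta,\qquad \Pr(x,y\in I)\leq\theta^2
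\]
for all vertices $x$ and all edges $xy$. Let $A_1,\dots,A_m$ be independent random sets, each containing every vertex independently with probability $3\theta$. Then
\[
\Pr\big(K(A_1\cup\dots\cup A_m)\neq K\big)\leq2^{-m}\dim K .
\]
\end{lemma}

\begin{proof}
For a set $A$, a vertex $x$ and an edge $xy$, put
\begin{align*}
\Delta_x(A)&=\dim K(A\cup\{x\})-\dim K(A),\\
\Delta_{xy}(A)&=\dim K(A\cup\{x,y\})-\dim\big(K(A\cup\{x\})+K(A\cup\{y\})\big).
\end{align*}
Starting from $K(A)$, add first the spaces $K(A\cup\{x\})$ for $x\in I$, and then the spaces $K(A\cup\{x,y\})$ for the edges $xy$ in $I$. The result is $K$, and the individual additions raise the dimension by at most $\Delta_x(A)$ and $\Delta_{xy}(A)$ respectively. Averaging over $I$, we get
\begin{align}\label{deficit}
\dim K-\dim K(A)\leq\theta\sum_x\Delta_x(A)+\theta^2\sum_{xy}\Delta_{xy}(A).
\end{align}

Choose a basis of $K(A)$ from the given subspaces, and label each basis vector by a vertex or edge of $A$ from which it comes. For $x\in A$, the number $\Delta_x(A\setminus\{x\})$ is at most the number of basis vectors whose label involves $x$. For an edge $xy$ in $A$, the number $\Delta_{xy}(A\setminus\{x,y\})$ is at most the number of basis vectors labelled $xy$. Hence
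\begin{align}\label{pivotal}
\sum_{x\in A}\Delta_x(A\setminus\{x\})\leq2\dim K(A),\qquad
\sum_{xy\subset A}\Delta_{xy}(A\setminus\{x,y\})\leq\dim K(A).
\end{align}

Now take $A=A_1$ and let $\mu=\E\dim K(A)$. We have $\Delta_x(A)\leq\Delta_x(A\setminus\{x\})$, because the left side vanishes when $x\in A$. Likewise $\Delta_{xy}(A)\leq\Delta_{xy}(A\setminus\{x,y\})$. The set $A\setminus\{x\}$ is independent of the event $x\in A$, and the same holds for pairs. So \eqref{pivotal} gives
\[
3\theta\sum_x\E\Delta_x(A)\leq2\mu,\qquad 9\theta^2\sum_{xy}\E\Delta_{xy}(A)\leq\mu .
\]
By \eqref{deficit}, $\dim K-\mu\leq\frac79\mu$. Thus the expected codimension of $K(A_1)$ is at most $\frac12\dim K$.

The hypotheses pass to every quotient of $K$. Applying the same bound to $K/K(A_1)$ and $A_2$, and continuing, we find that the expected codimension of $K(A_1)+\dots+K(A_m)$ is at most $2^{-m}\dim K$. Markov's inequality finishes the proof.
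\end{proof}

\subsection{Period relations}

\begin{proof}[Proof of Theorem \ref{closed periods}]
We may assume that $F\neq0$. Put $s=s(F)$, so that $1\leq s\leq\varphi(M)$. Let $X=\mathbb{P}^1(\Z/M\Z)$, and write $\bar u\in X$ for the point represented by a primitive vector $u$. Call $\bar u$ and $\bar v$ \emph{adjacent} if $(u,v)$ is a basis. Each point has $M$ neighbours, and two adjacent points have $\varphi(M)$ common neighbours. For adjacent $a,b$ put
\[
W_{ab}:=\operatorname{span}\{[u,v]:\ \bar u=a,\ \bar v=b\}.
\]
This space has dimension $s$, and $W_{ab}=W_{ba}$ by \eqref{symbols}.

\medskip
\noindent\emph{Step 1: a small spanning set.} Call $A_0\subset X$ \emph{spanning} if, for every ordered adjacent pair $(a,b)$, the space $W_{ab}$ is spanned by the symbols $[u,v]$ with
\[
\bar u=a,\qquad \bar v=b,\qquad \overline{u+v}\in A_0 .
\]
Every $G$-translate of a spanning set is spanning. We claim that there is a spanning set with
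\begin{align}\label{A0}
|A_0|\ll s\eta\log M .
\end{align}

Fix $(a,b)$. A common neighbour $x$ determines a pair $(u,v)$ with $\bar u=a$, $\bar v=b$ and $\overline{u+v}=x$, up to a common unit factor. Since scalar matrices act through a character, $x$ determines a line $k[u,v]\subset W_{ab}$. These lines span $W_{ab}$, and the stabilizer of $(a,b)$ in $G$ permutes the common neighbours transitively. Choose $s$ common neighbours whose lines span $W_{ab}$. If $Z\subset W_{ab}$ has codimension $e$, then every translate of this family under the stabilizer has at least $e$ lines outside $Z$. By averaging, a proportion at least $e/s$ of the common neighbours have their line outside $Z$.

A uniformly random point of $X$ therefore enlarges $Z$ with probability at least $e/(s\eta)$. After $n$ independent choices, the expected codimension of the span of the lines obtained is at most $s\exp(-n/(s\eta))$. There are at most $M^3$ pairs $(a,b)$, and $s\leq M$. For $n=\lceil5s\eta\log M\rceil$, the sum of all these expectations is less than $1$. This proves \eqref{A0}. Fix such a set $A_0$ and put
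\[
D:=s|A_0|.
\]

\medskip
\noindent\emph{Step 2: the relations at one point.} Fix $a\in X$, and let $X_a$ be its set of neighbours. For $C\subset X$, form the external direct sum
\[
\cW_C:=\bigoplus_{b\in C\cap X_a}W_{ab}.
\]
For a basis $(u,v)$ with $\bar u=a$, let $\langle u,v\rangle\in\cW_X$ be the vector $[u,v]$ placed in the summand indexed by $\bar v$. Let $\cR_C\subset\cW_C$ be the span of the elements
\begin{align}\label{local relation}
\langle u,v\rangle-\langle u,u+v\rangle,\qquad \bar u=a,\quad \bar v\in C,\quad\overline{u+v}\in C.
\end{align}
The two points $\bar v$ and $\overline{u+v}$ in such a relation are adjacent to each other. Put $P_C=\cW_C/\cR_C$. We say that $C$ is \emph{complete at $a$} if the natural map $P_C\to P_X$ is bijective.

Since $A_0$ is spanning, every vector in the summand indexed by $b$ is congruent modulo $\cR_{A_0\cup\{b\}}$ to a vector of $\cW_{A_0}$. We can thus choose a linear projection $\pi:\cW_X\to\cW_{A_0}$ such that $w-\pi(w)\in\cR_{A_0\cup\{b\}}$ for all $w$ in that summand. For $C\supset A_0$, the kernel of $\pi$ on $\cW_C$ lies in $\cR_C$, so $\pi$ induces an isomorphism $P_C\cong\cW_{A_0}/\pi(\cR_C)$. Setting $K:=\pi(\cR_X)$, we obtain, for $C\supset A_0$,
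\begin{align}\label{criterion}
C\text{ is complete at }a\quad\Longleftrightarrow\quad\pi(\cR_C)=K .
\end{align}

As $\dim K\leq D$, the space $K$ is spanned by the images of at most $D$ relations \eqref{local relation}. Each involves two points. Hence some set $I_0\supset A_0$ with $|I_0|\leq3D$ is complete at $a$.

Let $B$ be the stabilizer of $a$ in $G$. An element $g\in B$ acts on $\cW_X$ by $\langle u,v\rangle\mapsto\langle gu,gv\rangle$, and carries $\cW_C$ and $\cR_C$ to $\cW_{gC}$ and $\cR_{gC}$. So $gI_0$ is complete at $a$. Every set $C\supset gI_0$ is also complete at $a$. Indeed, $P_{gI_0}\to P_C$ is surjective because $gI_0$ contains the spanning set $gA_0$, and its composite with $P_C\to P_X$ is bijective.

\medskip
\noindent\emph{Step 3: one set that is complete everywhere.} We claim that there is a set $A\supset A_0$, complete at every point of $X$, with
\begin{align}\label{A}
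|A|\ll\eta D\log M .
\end{align}
Put $\theta=3D/\varphi(M)$. If $\theta>1/3$, then $|X|=\eta\varphi(M)<9\eta D$, and we take $A=X$. Assume therefore that $\theta\leq1/3$.

For fixed $a$, we apply Lemma \ref{sampling} to the adjacency graph on $X_a$, with
\[
K_x=\pi(\cR_{A_0\cup\{x\}}),\qquad K_{xy}=\pi(\cR_{\{x,y\}}).
\]
For $C\subset X_a$ we have $K(C)\subset\pi(\cR_{A_0\cup C})$, with equality if $C$ is non-empty. Let $I=gI_0\cap X_a$, where $g$ is uniformly distributed in $B$. This set is non-empty, since a spanning set meets $X_a$. By Step 2, $A_0\cup gI_0$ is complete at $a$, so $K(I)=K$ by \eqref{criterion}.

We can identify $X_a$ with $\Z/M\Z$ so that $B$ acts through the full affine group, and two points are adjacent when their difference is a unit. Thus $B$ is transitive on the $M$ vertices and on the $M\varphi(M)$ ordered adjacent pairs. It follows that, for each vertex $x$ and each edge $xy$,
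\[
\Pr(x\in I)\leq\frac{3D}{M}\leq\theta,\qquad
\Pr(x,y\in I)\leq\frac{9D^2}{M\varphi(M)}\leq\theta^2 .
\]
The hypotheses of the lemma are therefore satisfied.

Let $m=\lceil\log_2(3D|X|)\rceil\ll\log M$. Let $A'$ be the union of $m$ independent random subsets of $X$, each containing every point independently with probability $3\theta$. This distribution does not depend on $a$. By Lemma \ref{sampling} and \eqref{criterion}, the probability that $A_0\cup A'$ fails to be complete at some point is at most $|X|2^{-m}D\leq1/3$. Also $\E|A'|\leq3\theta m|X|=9m\eta D$, so $|A'|\leq18m\eta D$ with probability at least $1/2$. Some choice of $A=A_0\cup A'$ then has both required properties.

\medskip
\noindent\emph{Step 4: partial fractions.} Let $Y\subset V$ be the sum of the spaces $W_{ab}$ over all adjacent $a,b\in A$. By the spanning property and the three-term relation, $Y$ is already the sum of those with $a\in A$ and $b\in A_0$. From \eqref{A0} and \eqref{A},
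\begin{align}\label{Y}
\dim Y\leq D|A|\ll\eta D^2\log M\ll s^4(\eta\log M)^3 .
\end{align}

Fix $a\in X$ again. The summation map $\cW_A\to V$ sends the relation \eqref{local relation} to $[u+v,v]$. It therefore maps $\cR_A$ into $Y$ and induces a map $P_A\to V/Y$. By completeness we obtain a linear map
\[
\sigma_a:\ \cW_X\longrightarrow P_X\cong P_A\longrightarrow V/Y .
\]
It kills all the relations \eqref{local relation}, and it sends $\langle u,v\rangle$ to the class of $[u,v]$ whenever $\bar v\in A$.

For fixed $u$, the unit $d=\det(u,v)$ determines $v$ up to adding an integer multiple of $u$. Hence
\[
\alpha(u,d):=\sigma_{\bar u}\langle u,v\rangle\in V/Y
\]
depends only on $u$ and $d$. Since $[-u,-v]=[u,v]$, we have $\alpha(-u,d)=\alpha(u,d)$. We claim that, for every basis $(u,v)$ of determinant $d$,
\begin{align}\label{partial fractions}
[u,v]\equiv\alpha(u,d)-\alpha(v,d)\pmod Y .
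\end{align}

Let $a=\bar u$ and $b=\bar v$, and let $\sigma_a^b:W_{ab}\to V/Y$ be the restriction of $\sigma_a$ to the summand indexed by $b$. Put $w=[u,v]=-[v,-u]$. As $\det(v,-u)=d$, the claim reads
\[
w\equiv\sigma_a^b(w)+\sigma_b^a(w)\pmod Y .
\]
This is linear in $w\in W_{ab}$, so it is enough to check \eqref{partial fractions} when $\overline{u+v}\in A_0$. In that case
\begin{align*}
\alpha(u,d)&=\sigma_a\langle u,u+v\rangle\equiv[u,u+v],\\
\alpha(v,d)&=\sigma_b\langle v,-u-v\rangle\equiv[v,-u-v]=-[u+v,v],
\end{align*}
and \eqref{partial fractions} is the three-term relation in \eqref{symbols}.

Summing \eqref{partial fractions} along a closed path of determinant $d$ gives $\alpha(u_n,d)-\alpha(u_0,d)=0$. Therefore $V^0(F)\subset Y$, and \eqref{Y} proves the theorem.
\end{proof}

\subsection{The period function of a newform}

\begin{proof}[Proof of Proposition \ref{twists}]
We use the slash operator $(h|\beta)(z)=h(\beta z)\frac{d(\beta z)}{dz}$ of weight $2$. Put $h(z)=M^{-1}f(z/M)$.

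(1) Suppose that the top row of $g'\in\SL_2(\Z)$ is congruent modulo $M$ to $t$ times that of $g$. Then $\gamma=g'g^{-1}$ has top row congruent to $(t,0)$. Its conjugate $\diag(1,M)\,\gamma\,\diag(1,M)^{-1}$ lies in $\Gamma_0(M)\subset\Gamma_0(N)$, so $h|\gamma=\bar\psi(t)h$. Thus
\[
h_{x,y}:=h|g\in S_2(\Gamma(M))
\]
depends only on the top row $(x,y)$ of $g$ modulo $M$, and $h_{tx,ty}=\bar\psi(t)h_{x,y}$. Set
\[
J(x,y):=2\pi i\int_0^{i\infty}h_{x,y}(z)\,dz=\Lambda\Big(\frac{g\infty}{M}\Big)-\Lambda\Big(\frac{g0}{M}\Big).
\]
Changing the signs of the off-diagonal entries of $g$ changes the signs of $g\infty$ and $g0$. Hence
\begin{align}\label{FJ}
F(x,y)=\frac{J(x,y)\pm J(x,-y)}{2\Omega^\pm}.
\end{align}
This shows that $F$ is well defined and homogeneous. The relations \eqref{period relations} follow from \eqref{F}, because $S$, $T$ and $T'$ send the pair $(0,\infty)$ to $(\infty,0)$, $(1,\infty)$ and $(0,1)$ respectively.

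(2) For a prime $q\nmid M$, let $\mathcal{D}_q$ be the set of integer matrices of determinant $q$ that are congruent to $\diag(1,q)$ modulo $M$. Define
\[
H|T_q:=\sum_{\beta\in\Gamma(M)\backslash\mathcal{D}_q}H|\beta,\qquad H\in S_2(\Gamma(M)).
\]
As representatives we may take $\mat{1}{jM}{0}{q}$ for $0\leq j<q$, together with $\tau\diag(q,1)$, where $\tau\in\SL_2(\Z)$ is congruent to $\diag(q^{-1},q)$ modulo $M^2$. Under the embedding $H(z)\mapsto H(Mz)$ of $S_2(\Gamma(M))$ into $S_2(\Gamma_1(M^2))$, this operator therefore becomes the usual $T_q$. In particular $h|T_q=a_qh$.

Given $g\in\SL_2(\Z)$ with top row $(x,y)$, choose $g'\in\SL_2(\Z)$ congruent modulo $M$ to $\diag(1,q)^{-1}g\diag(1,q)$. Its top row is congruent to $(x,qy)$, and $g\mathcal{D}_q=\mathcal{D}_qg'$. Consequently $h_{x,y}|T_q=a_qh_{x,qy}$. The form
\[
H:=\sum_t\bar\chi(t)h_{x,ty}
\]
thus satisfies $H|T_q=a_q\chi(q)H$ for all $q\nmid M$. By the theory of newforms and strong multiplicity one \cite[\S4.6]{miyake}, there is a finite expansion
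\[
H(Mz)=\sum_{d\geq1}c_df_\chi(dz).
\]

The Fourier coefficients of $h$ lie in $\cO$, and $\cO$ contains $\Z[1/M,e^{2\pi i/M}]$. By the $q$-expansion principle \cite[\S1.6]{katz}, a form on $\Gamma(M)$ with coefficients in such a ring at one cusp has coefficients in it at every cusp. So $H$ has coefficients in $\cO$. Since $f_\chi$ has integral coefficients and leading coefficient $1$, induction on $d$ shows that all the $c_d$ lie in $\cO$. Only divisors $d$ of $M^2$ occur, and these are units of $\cO$. Therefore
\[
\sum_t\bar\chi(t)J(x,ty)=2\pi i\int_0^{i\infty}H(z)\,dz=-M\Big(\sum_d\frac{c_d}{d}\Big)L(f_\chi,1)\in L(f_\chi,1)\,\cO .
\]
By \eqref{FJ}, $F_\chi(x,y)$ is this number multiplied by $(1\pm\chi(-1))/(2\Omega^\pm)$. This proves (2).
\end{proof}

For the rest of this subsection, assume that $\bar\rho$ is irreducible. Let $k=\cO/\lambda$, and let $\xi:\mathbb{P}^1(\Q)\to k$ be the reduction of $\xi^\pm$. Let $\Pi$ be the $k$-span of the functions
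\[
r\longmapsto\xi(xr+y),\qquad x\in\Q_{>0},\ y\in\Q .
\]
Each $\omega\in\Pi$ vanishes at $\infty$. Since $f$ is invariant under $\Gamma_1(N)$, it also satisfies
\begin{align}\label{cocycle}
\omega(\gamma r)=\omega(r)+\omega(\gamma\infty),\qquad\gamma\in\Gamma(Q),
\end{align}
for some integer $Q$ depending on $\omega$. The next lemma is the version of Ihara's lemma that we need.

\begin{lemma}\label{ihara}
Let $\omega\in\Pi$ be non-zero.
\begin{enumerate}
\item The function $\omega$ is not invariant under any congruence subgroup of $\SL_2(\Z)$.
\item For a prime $p$, it is not an eigenvector of the operator $(\delta_p\omega)(r)=\omega(pr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\omega$ is invariant under $\Gamma(Q)$, and write it as a finite combination of functions $\xi(xr+y)$. After replacing $Q$ by a multiple, we may assume that $N\ell\mid Q$ and that all the numbers $Qx$ and $Qy$ are integers. Let $q\equiv1\pmod Q$ be a prime dividing none of the $Qx$. The function $\xi$ has period $1$ and satisfies the Hecke relation
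\[
\xi(qz)+\sum_{j=0}^{q-1}\xi\Big(\frac{z+j}{q}\Big)=a_q\xi(z).
\]
Apply this with $z=xr+y$. As $(q-1)y$ is an integer and $Qx$ is prime to $q$, we obtain
\[
\omega(qr)+\sum_{j=0}^{q-1}\omega\Big(\frac{r+Qj}{q}\Big)=a_q\omega(r).
\]
The $q+1$ arguments on the left are represented by primitive integer vectors congruent modulo $Q$ to a primitive vector representing $r$. They are therefore $\Gamma(Q)$-equivalent to $r$. Since $\omega\neq0$, it follows that $a_q=q+1=2$ in $k$.

By Chebotarev's theorem, every element of the normal subgroup $\mathrm{Gal}(\overline{\Q}/\Q(e^{2\pi i/Q}))$ has trace $2$ and determinant $1$ in $\bar\rho$. The image of this subgroup is then a finite $\ell$-group, so it fixes a non-zero vector. By irreducibility it acts trivially. But then $\bar\rho$ has abelian image, which is impossible for an irreducible two-dimensional representation over the algebraically closed field $k$.

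(2) Suppose that $\omega$ is an eigenvector of $\delta_p$. The eigenvalue is non-zero, since $\delta_p$ is invertible. Evaluating \eqref{cocycle} at a fixed point of $\gamma$ shows that $\omega$ is invariant under $\mat{1}{Q}{0}{1}$ and $\mat{1}{0}{Q}{1}$. It is then invariant under their conjugates by all powers of $\diag(p,1)$, and hence under the group generated by
\[
\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad\begin{pmatrix}1&0\\b&1\end{pmatrix},\qquad b\in Q\,\Z[1/p].
\]
This group has finite index in $\SL_2(\Z[1/p])$ by Vaserstein's theorem \cite{vaserstein,liehl}. Every subgroup of finite index in $\SL_2(\Z[1/p])$ contains a principal congruence subgroup \cite{serre}. This contradicts (1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Let $c_M(j)=\sum_{(t,M)=1}e^{2\pi itj/M}$ be the Ramanujan sum, with $t$ running modulo $M$. The form $\sum_{(n,M)=1}a_ne^{2\pi inz}$ can be obtained from $f$ in two ways: as $M^{-1}\sum_jc_M(j)f(z+j/M)$, or by removing the Euler factors at the primes dividing $M$. We integrate both expressions as in \eqref{Lambda}. Since $c_M$ is even, the resulting identity passes from $\Lambda$ to $\xi$:
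\begin{align}\label{depletion}
\frac1M\sum_{j\bmod M}c_M(j)\,\xi\Big(r+\frac jM\Big)=\bigg(\prod_{p\mid M}\Big(1-\frac{a_p}{p}\delta_p+\frac{\psi(p)}{p}\delta_p^2\Big)\xi\bigg)(r).
\end{align}
Here $\psi(p)=0$ for $p\mid N$. Each polynomial in $\delta_p$ on the right is non-zero and splits into linear factors over $k$. By Lemma \ref{ihara}(2), it acts injectively on $\Pi$. As $\xi\neq0$, the function \eqref{depletion} is non-zero, and so is
\[
\omega(r):=\frac1M\sum_{j\bmod M}c_M(j)\,\xi\Big(\frac{r+j}{M}\Big).
\]
This function satisfies \eqref{cocycle} with $Q=M$, because all the forms $f((z+j)/M)$ are invariant under $\Gamma(M)$. By Lemma \ref{ihara}(1), there is $\gamma\in\Gamma(M)$ with $\omega(\gamma\infty)\neq0$.

The Euclidean algorithm provides integer column vectors
\[
u_0=\binom10,\ u_1,\ \dots,\ u_n=\pm\gamma u_0,\qquad\det(u_i,u_{i-1})=1 .
\]
Modulo $M$ they form a closed path. Let $\Phi\in V^0(\overline F)$ be its period. If $g_i$ has columns $u_i$ and $u_{i-1}$, then $(1,j)g_i$ is the top row of $T^jg_i$. So \eqref{F} gives a telescoping sum:
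\[
(T^j\Phi)(1,0)=\Phi(1,j)=\sum_{i=1}^n\overline F\big((1,j)g_i\big)=\xi\Big(\frac{\gamma\infty+j}{M}\Big).
\]
Hence the operator $e=M^{-1}\sum_jc_M(j)T^j$ satisfies $(e\Phi)(1,0)=\omega(\gamma\infty)\neq0$.

Since $\ell\nmid M$, the matrix $T$ acts semisimply on $V$, and $e$ is the projection onto the eigenspaces belonging to the primitive $M$-th roots of unity. Thus some primitive root $\zeta$ is an eigenvalue of $T$ on $V^0(\overline F)$. This space is stable under $G$, and $T$ is conjugate in $G$ to $T^t$ for every unit $t$. All $\varphi(M)$ distinct numbers $\zeta^t$ are therefore eigenvalues of $T$ on $V^0(\overline F)$, which proves the proposition.
\end{proof}

\subsection{Arithmetic applications}

\begin{proof}[Proof of Theorem \ref{nonvanishing}]
Let $\Sigma$ be the set of characters counted in the theorem. By Fourier inversion,
\[
F(x,ty)=\frac{1}{\varphi(M)}\sum_{\chi\bmod M}\chi(t)F_\chi(x,y).
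\]
By Proposition \ref{twists}(2), the function $F_\chi/\varphi(M)$ takes values in $\lambda$ whenever $\chi\notin\Sigma$. Consider the matrix with rows indexed by the units $t$, columns indexed by the primitive vectors $(x,y)$, and entries
\[
\frac{1}{\varphi(M)}\sum_{\chi\in\Sigma}\chi(t)F_\chi(x,y).
\]
Its entries lie in $\cO$ and reduce to $\overline F(x,ty)$. Its rank over $\overline{\Q}$ is at most $|\Sigma|$, so all its minors of order $|\Sigma|+1$ vanish. Up to scalars, the rows of its reduction are the diagonal translates of $\overline F$. Hence $s(\overline F)\leq|\Sigma|$.

Proposition \ref{large} and Theorem \ref{closed periods} now give
\[
\varphi(M)\leq\dim V^0(\overline F)\ll|\Sigma|^4(\eta\log M)^3 .
\]
By \eqref{eta}, we have $M\leq\eta\varphi(M)$ and $\eta^4\ll\log M$. Therefore $M\ll|\Sigma|^4(\log M)^4$ with an absolute constant, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{elliptic}]
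The representation $E[\ell]$ is odd and irreducible, and $\ell$ is odd, so $\bar\rho$ is irreducible. Take $M=Np$. For large $C$ we have $p\nmid N$, hence $\ell\nmid M\varphi(M)$, and also $cM^{1/4}/\log M\geq2N$. At most $\varphi(N)$ characters modulo $M$ have conductor prime to $p$. Discarding them leaves at least $\frac c2M^{1/4}/\log M$ characters of each parity with $\ord\cL(\chi)\leq0$.

It remains to check that $\cL(\chi)\in\cO$. Let $\chi$ be primitive of conductor $m\mid M$. As $E$ is semistable, $L(f_\chi,s)=\sum a_n\chi(n)n^{-s}$. Birch's formula then reads
\[
\sum_{a\bmod m}\bar\chi(a)\,\xi^\pm\Big(\frac am\Big)=\tau(\bar\chi)\,\cL(\chi),\qquad\chi(-1)=\pm1 .
\]
The left side lies in $\cO$, and the Gauss sum $\tau(\bar\chi)$ is a unit of $\cO$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{level}]
By Ribet \cite[Theorem 2.1]{ribet2}, $\bar\rho$ is irreducible for all but finitely many $\ell$. Choose such a prime with $\ell\nmid N$, and apply Theorem \ref{nonvanishing} with $M=N$. Each value counted there has finite valuation and is therefore non-zero.
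\end{proof}

\end{document}
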